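# Digons, tangencies and lenses of circles: the exponent is 4/3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $n$ circles in the plane form $O(n^{4/3+\varepsilon})$ digons, tangencies and nonoverlapping lenses, and can be cut into $O(n^{4/3+\varepsilon})$ pseudosegments. It follows that $n$ points and $n$ circles have $O(n^{4/3+\varepsilon})$ incidences. The exponent $4/3$ is optimal in each case. The same results hold for vertical parabolas.

## 1. Introduction

A *lens* consists of two arcs, on two different curves, with the same two endpoints. Lenses are *nonoverlapping* if no two share an arc of positive length. A *digon* is a face of the arrangement bounded by two edges that form a lens. A *tangency* is a pair (point, tangent line) common to at least two curves. Arcs are *pseudosegments* if any two meet at most once.

### Previous results

Ackerman, Damásdi, Keszegh, Pinchasi and Raffay proved Grünbaum's bound of $2n-2$ digons for simple arrangements of *pairwise intersecting* circles [1], and then pseudocircles [2]. For arbitrary circles, they record a gap between $\Omega(n^{4/3})$ and roughly $n^{3/2}$ [1]. The same gap occurs in two related problems, and it governs a third.

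* **Cutting into pseudosegments.** Tamaki and Tokuyama [21] proved $O(n^{5/3})$. This was improved to $O(n^{3/2+\varepsilon})$ [5, 4], to $O(n^{3/2}\log n)$ [17], and to $O(n^{3/2})$ [15].
* **Tangencies.** Wolff [23] derived $O(n^{3/2+\varepsilon})$ from the methods of [8]. Ellenberg, Solymosi and Zahl [12] proved $O(n^{3/2})$. Maldague and Ortiz [16] went below $3/2$ for well-spaced circles.
* **Point–circle incidences.** The cutting bounds give $O(m^{2/3}n^{2/3}+m^{6/11}n^{9/11}+m+n)$ for $m$ points and $n$ circles. For $m=n$ this is $O(n^{15/11})$.

A very recent preprint [10] improves the cutting bound for circles and parabolas. It lowers the incidence exponent for $m=n$ from $15/11\approx1.364$ to $61/45\approx1.356$.

### New results

A *parabola* means a real polynomial of degree at most two, or its graph. Throughout, $\varepsilon>0$ is arbitrary, and implied constants may depend on it.

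**Theorem 1.** *For any $n$ circles, or any $n$ parabolas:*

1. *every family of nonoverlapping lenses has $O(n^{4/3+\varepsilon})$ members;*
2. *the curves can be cut into $O(n^{4/3+\varepsilon})$ pseudosegments;*
3. *there are $O(n^{4/3+\varepsilon})$ digons;*
4. *there are $O(n^{4/3+\varepsilon})$ tangencies.*

**Theorem 2.** *The number of incidences between $m$ points and $n$ circles, or $n$ parabolas, is*
$$O\big(m^{2/3}n^{2/3}+m^{1/2}n^{5/6+\varepsilon}+m+n\big).$$

Theorem 1 is sharp up to the $\varepsilon$, by a standard construction. Take points and lines with $\Omega(n^{4/3})$ incidences. Replace the points by circles of a tiny radius $\rho$, shift the lines by $\rho$ or slightly less, and invert. Narrow parabolas work in the same way, without the inversion.

Up to the $\varepsilon$, Theorem 2 is sharp for circles when $m\ge n$, by inverting point–line examples. For parabolas it is sharp in all ranges. In Elekes's grid [11], the points $[k]\times[3k^2\ell]$ and the parabolas with coefficients in $[\ell]\times[k\ell]\times[k^2\ell]$ have $k^4\ell^3=\Theta(m^{1/2}n^{5/6})$ incidences.

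We claim no new bound for general pseudocircles.

### Method

As in [4, 5], we cover the crossing pairs by bicliques, in which the pairwise intersecting theory applies. The new point is that a bound on such covers improves itself.

Any cover bound lets us cut curves into arcs among which lenses are rare. At coarse scales, such arcs can be partitioned as efficiently as a two-parameter family. While partitioning them, we can cut the curves on the *other* side at no extra cost, so the two sides can take turns. This yields the exponents
$$2,\quad \tfrac32,\quad \tfrac{10}7,\quad \tfrac75,\quad\ldots\ \longrightarrow\ \tfrac43 .$$

### Tools

We use the crossing lemma and the following standard results. A hyperplane *crosses* a set if it meets the set without containing it.

* **Hanani–Tutte** [22]. A graph is planar if it has a drawing in which independent edges cross an even number of times.
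* **Cuttings** [7]. For $n$ lines and $r\ge1$, the plane splits into $O(r^2)$ relatively open convex cells, each crossed by at most $n/r$ lines.
* **Polynomial partitioning** [13]. For $m$ points in $\mathbb R^3$ and $R\ge 1$, there is a nonzero polynomial $P$ of degree at most $R$ such that each component of $\{P\ne0\}$ contains $O(m/R^3)$ of the points. The complement of a hypersurface of degree $R$ in $\mathbb R^d$ has $O(R^d)$ components.
* **Real algebra** [6]. In a fixed number of variables, cylindrical algebraic decomposition and quantifier elimination have complexity polynomial in the number and degrees of the input polynomials.
* **Simplicial partitions** [18]. For $2\le s<n$, any $n$ points in $\mathbb R^3$ split into classes of size between $s$ and $2s$, each inside a relatively open simplex, so that every plane crosses $O((n/s)^{2/3})$ of the simplices.

## 2. Covers

Identify $f=qx^2+px+y$ with $(q,p,y)\in\mathbb R^3$, and write $q(f)=q$. If $q(f)\ne q(g)$, the *centre* $t(f,g)$ is the zero of $(f-g)'$.

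A finite set of parabolas is *generic* if all its coefficients are algebraically independent over $\mathbb Q$. Then no two graphs are tangent, no three are concurrent, and the centres are distinct and irrational. Each pair has one of two *types*: crossing or disjoint.

Sets $A,B$ are *separated* if every leading coefficient in one is smaller than every leading coefficient in the other. The biclique $A\times B$ has *size* $|A|+|B|$. It is *homogeneous* if $A,B$ are separated and all its pairs have the same type.

The *cost* of a set of unordered pairs is the minimum of $\sum(\text{size})^{4/3}$ over all covers of the set by homogeneous bicliques. Cost is monotone and subadditive. Let $c(N)$ be the maximum cost of $A\times B$, where $A,B$ are separated, $A\cup B$ is generic, and $|A|,|B|\le N$.

**Theorem 3.** $c(N)=O(N^{4/3+\varepsilon})$.

By repeatedly splitting at the median leading coefficient, we have for every $\gamma>1$:
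$$c(N)=O(N^\gamma)\ \Longrightarrow\ \text{all pairs of a generic $k$-set have total cost }O(k^\gamma).\tag{1}$$

An *arc* is a pair $(f,W)$, where $W$ is an interval called its *window*. For a family $\mathcal A$ of arcs whose parabolas are separated from $B$, the *relevant pairs* are
$$\operatorname{Rel}(\mathcal A,B)=\{(f,b):(f,W)\in\mathcal A,\ b\in B,\ t(f,b)\in W\}.$$

**Lemma 4.** *Fix $\theta>4/3$. If all pairs in $\operatorname{Rel}(\mathcal A,B)$ have the same type, then its cost is $O((|\mathcal A|+|B|)^\theta)$.*

*Proof.* Consider containment between $n$ points and $n$ half-planes, with repetitions allowed. Let $G(n)$ be the worst-case minimum of $\sum(\text{size})^\theta$ over covers of this relation by bicliques contained in it.

Apply a cutting with constant parameter $r$, and subdivide the point sets of its cells. Apart from $O_r(1)$ bicliques, this leaves $O(r^2)$ subproblems with at most $n/r^2$ points and $n/r$ half-planes. Repeating in the dual plane gives
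$$G(n)\le Cr^4G(n/r^3)+O_r(n^\theta).$$
For large $r$ this implies $G(n)=O(n^\theta)$.

The condition $t(f,b)\in W$ prescribes the signs of $(f-b)'$ at the two ends of $W$. It therefore says that the point $(q,p)$ of $b$ lies in two half-planes determined by the arc. Cover the first condition, and then cover the second within each resulting biclique. The final bicliques contain only relevant pairs, so they are homogeneous. ∎

### Close pairs

For an interval $W$ with rational endpoints $s<t$, put
$$f[W]=qst+p(s+t)/2+y.$$
This is the middle Bernstein coefficient of $f$:
$$f\big(s+z(t-s)\big)=f(s)(1-z)^2+2f[W]\,z(1-z)+f(t)z^2.\tag{2}$$
Each of $f(s),f[W],f(t)$ is injective on a generic set.

Call $f,g$ *close on $W$* if one of $d=\pm(f-g)$ satisfies
$$d(s)>0,\qquad d[W]<0,\qquad d(t)>0.$$
By (2), this $d$ has $q(d)>0$ and $d'(s)<0<d'(t)$. Thus the centre of the pair, and its crossings if there are any, lie in the interior of $W$. We allow disjoint pairs to be close because closeness is then comparability in a three-dimensional dominance order.

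If $d=q(x-c)^2+e$, then $d[W]=q(s-c)(t-c)+e$. Hence, for intervals $W_1,W_2,\ldots$ with disjoint interiors, listed from left to right,
$$\text{the sequence }d[W_1],d[W_2],\ldots\text{ changes sign at most twice.}\tag{3}$$

## 3. Lenses in one biclique

The drawing rule and the sampling strategy in this section come from Agarwal et al. [4]. We prove the versions we need.

Consider continuous functions on $\mathbb R$ such that any two graphs meet at most twice, graphs cross wherever they meet, and no three are concurrent. Families $A,B$ form a *crossing biclique* if
$$I(a,b)=\{x:a(x)>b(x)\}$$
is a nonempty bounded interval for all $a\in A$ and $b\in B$. Put
$$\Lambda(a,b)=\{(x,y):b(x)<y<a(x)\},\qquad k=|A|+|B|.$$

**Lemma 5.** *In a crossing biclique, let $E\subseteq A\times B$ have pairwise disjoint regions $\Lambda(a,b)$. Then $|E|\le2k$.*

*Proof.* Replace each region by an inclusion-minimal region of the biclique contained in it. We may therefore assume that all regions of $E$ are minimal.

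Let $(a,b),(a',b')$ be independent edges of $E$. We claim that there are $s,s'$ with
$$a>a',\ \ a>b',\ \ b>b'\ \text{ at }s;\qquad a'>a,\ \ a'>b,\ \ b'>b\ \text{ at }s'.\tag{4}$$
If $s$ did not exist, the closed sets $\{a\le a'\}$ and $\{b\le b'\}$ would cover $I(a,b')$. They have no common point there, since $b\le b'<a\le a'$ would make the two regions intersect. So one of them contains $I(a,b')$. Then $\Lambda(a,b')$ is properly contained in $\Lambda(a',b')$ or in $\Lambda(a,b)$, contradicting minimality. The existence of $s'$ is symmetric.

Place the vertices on a vertical line in their order $\prec$ near $x=-\infty$. All of $A$ precedes all of $B$. Draw $(a,b)$ as a $y$-monotone curve. It passes to the right of an intermediate vertex $f$ if, scanning from the left, $f$ meets $a$ before it meets $b$. Otherwise it passes to the left.

We show that independent edges cross evenly. Assume $a\prec a'$. Symmetry below refers to the reflection $y\mapsto-y$, which exchanges $A$ and $B$.

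*Case 1: $a\prec a'\prec b'\prec b$.* We must show that $a'$ and $b'$ first meet the same member of $\{a,b\}$.

Suppose $a'$ first meets $a$, and $b'$ first meets $b$. Since $a(s)>b'(s)$, the first crossing of $b,b'$ precedes $s$. Since $b(s)>b'(s)$, so does their second crossing. Hence $s'<s$. Symmetrically $s<s'$, a contradiction.

Suppose instead that $b'$ first meets $a$, at $x_1$, and $a'$ first meets $b$, at $x_2$. By symmetry assume $x_1\le x_2$. By (4), both $s$ and $s'$ exceed $x_2$. Moreover $a>b'$ on $(x_1,s]$ and $a'>b$ on $(x_2,s']$. At $x_2$ we have $b'\le a<a'=b$. So somewhere in $(x_2,\min(s,s'))$, either $a=a'$ or $b=b'$. At that point $\min(a,a')>\max(b,b')$, and the two regions intersect.

*Case 2: $a\prec a'\prec b\prec b'$.* Let $x_0$ be the left endpoint of $I(a',b)$. We must show that $a,a'$ meet before $x_0$ if and only if $b,b'$ do.

By symmetry, suppose that only $b,b'$ do. Then $s>x_0$, and $b>b'$ on $[x_0,s]$. If $s\in I(a',b)$, then $b'<b<a'<a$ at $s$, and the two regions intersect. Otherwise $\Lambda(a',b)\subsetneq\Lambda(a',b')$, contradicting minimality.

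By Hanani–Tutte, the bipartite graph $E$ is planar. ∎

**Lemma 6.** *Take bounded intervals with disjoint interiors, called slots. Assign each edge of $E\subseteq A\times B$ to a slot so that the edges in each slot form a matching. Suppose that either*

* *(i) $A,B$ form a crossing biclique, and the crossings of each edge lie in the interior of its slot; or*
* *(ii) $A\cup B$ is a generic set of parabolas, $a<b$ everywhere for all $(a,b)\in A\times B$, and each edge is close on its slot.*

*Then $|E|=O(k^{4/3})$.*

*Proof.* In each case we define $O(k^2)$ *conflicts* between independent edges, so that a conflict-free subgraph has linearly many edges.

In (i), two edges conflict if their regions intersect. Lemma 5 gives the linear bound. Conflicting edges $(a,b),(a',b')$ share a slot. At its left end, $a<b'$ or $a'<b$, and both inequalities are reversed somewhere inside it. Thus $(a,b')$ or $(a',b)$ has a crossing inside the slot. That crossing determines the slot and both edges, so there are $O(k^2)$ conflicts.

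In (ii), any two edges in the same slot $W$ conflict. Then $a[W]>b'[W]$ or $a'[W]>b[W]$, so $(a,b')$ or $(a',b)$ is close on $W$. This pair determines the slot and both edges.

For the linear bound in (ii), consider in each slot the member of $A$ maximizing $a[W]$ and the member of $B$ minimizing $b[W]$. By (3), each gives a Davenport–Schinzel sequence of order two, so this extreme pair changes $O(k)$ times. It is close on every occupied slot, and a pair is close on at most one slot. Hence only $O(k)$ slots are occupied.

Finally, keep each function independently with probability $p$, and delete one edge from each surviving conflict. Taking expectations gives
$$p^2|E|-O(p^4k^2)\le O(pk).$$
Set $p=k^{-1/3}$. ∎

**Corollary 7.** *A crossing biclique has $O(k^{4/3}\log k)$ nonoverlapping lenses between $A$ and $B$.*

*Proof.* Reparametrize the axis so that the endpoints of the intervals $I(a,b)$ are integers in $[1,2k^2]$. Group the lenses into $O(\log k)$ classes with interval lengths in $[\ell,2\ell)$.

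For one class, take two tilings by slots of length $4\ell$, offset by $2\ell$. Each closed interval lies in the interior of a slot of one tiling. Within a slot every function has degree at most four, so the edges split into seven matchings. Apply Lemma 6(i). ∎

## 4. Sparse families of arcs

In Sections 4–6 we assume that
$$c(N)=O(N^\gamma)\quad\text{for some }\gamma\in(4/3,2],$$
and improve $\gamma$. Define $\alpha\in[0,2)$ by
$$(1+\alpha)(\gamma-1)=1.$$

Fix separated sets $A_0,B_0$ with generic union and at most $N$ members each, where $N$ is large. The notation $\tilde O$ hides factors $(\log N)^{O(1)}$.

Choose a bounded interval containing all centres of pairs in $A_0\cup B_0$. Divide it at rational points into $O(N^2)$ half-open intervals, each containing at most one centre. Take their number to be a power of two, and build a complete binary tree on them. We identify each *node* with its interval.

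For $h\ge1$, a family of arcs is *$h$-sparse* if:

* its windows are nodes on a single level of the tree; and
* for each of its arcs $(f,W)$, at most $h$ other arcs $(g,W)$ of the family have $f,g$ close on $W$.

Subfamilies of an $h$-sparse family are $h$-sparse. The next lemma is the only place where the hypothesis on $\gamma$ is used.

**Lemma 8.** *Let $B\subseteq A_0\cup B_0$, $|B|\le n$, $R\ge1$ and $h=n/R^{1+\alpha}\ge1$. For each $b\in B$ we can partition the root interval into nodes so that the resulting arcs, called* pieces, *number $\tilde O(Rn)$ in total, and the pieces on each level form an $h$-sparse family.*

*Proof.* By (1) and Lemma 6, a generic $k$-set has the following property. If for each node $W$ of one level we choose a matching of pairs close on $W$, then these matchings have $O(k^\gamma)$ edges in total.

Put $h_0=\lfloor h\rfloor$. For each node $W$, take the graph of pairs in $B$ that are close on $W$, and choose an edge-maximal subgraph $H_W$ of maximum degree at most $h_0$. Let $X_W$ be the set of vertices of degree exactly $h_0$ in $H_W$. By maximality, every close pair outside $X_W$ belongs to $H_W$.

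Sample $B$ with probability $p=1/(2h_0)$. An edge of $H_W$ becomes an isolated edge of the sampled subgraph with probability at least
$$p^2(1-p)^{2h_0}\ge p^2/4.$$
The isolated edges form matchings. The sample size $k$ satisfies $\mathbb E k^\gamma\le(\mathbb Ek^2)^{\gamma/2}=O((n/h)^\gamma)$. So on each level,
$$\sum_W|X_W|\le\frac2{h_0}\sum_W|E(H_W)|=O\big(h(n/h)^\gamma\big)=O(Rn).$$

For each $b$, start at the root, and split a non-leaf node $W$ whenever $b\in X_W$. This creates at most $n+\sum_W|X_W|=\tilde O(Rn)$ pieces, where the sum is now over all nodes. The pieces with a non-leaf window $W$ come from outside $X_W$, so each is close to at most $h$ others. On a leaf there is at most one close pair. ∎

We next show that a sparse family can be ordered in blocks, much as lines are ordered by slope. Write $f\lhd_W g$ if there are no $u<v$ in $W$ with
$$(g-f)(u)\ge0\ge(g-f)(v).$$

**Lemma 9.** *An $h$-sparse family of $k$ arcs with one window $W$, where $h<k\le N$, splits into $\tilde O(1)$ classes with the following property. Each class has an ordered partition into at most $2k/h$ blocks of size $O(h\log N)$. If $f$ is in the convex hull of a block and $g$ is in the convex hull of a later block, then $f\lhd_Wg$.*

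*Proof.* Let $s<t$ be the endpoints of $W$. Use the linear coordinates
$$f\mapsto\big(f(s),\,-f[W],\,f(t)\big).$$
Each point dominates at most $h$ others. Replace the coordinates by their ranks in $\{0,\ldots,k-1\}$. An *orthant* is a grid set $[0,x)\times[0,y)\times[0,z)$.

*Step 1: cover many points by few small orthants.* This is a form of shallow cutting for dominance; compare [3]. Sample a set $\Sigma$ with probability $1/(8h)$, and call an orthant *free* if it misses $\Sigma$. A point lies in no free orthant with probability at most $(h+1)/(8h)\le1/4$.

By Markov's inequality and a union bound over the $O(k^3)$ orthants, we can choose $\Sigma$ so that, for some $\lambda=\Theta(\log N)$:

* $|\Sigma|\le k/(2h)$;
* at least $k/2$ points lie in free orthants;
* every free orthant contains at most $\lambda h$ points.

There are at most $2|\Sigma|+1\le2k/h$ maximal free orthants. To see this, sweep in the third coordinate. Their bases are distinct quadrants, each maximal free at some moment, and inserting a sample point creates at most two new maximal free quadrants.

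*Step 2: isolate.* The maximal free orthants have at most $2\lambda k$ incidences with points. So at least $k/4$ points lie in between $1$ and $8\lambda$ of them. Retain each with probability $1/(16\lambda)$. For some outcome, $\Omega(k/\lambda)$ points are *private*, meaning that they lie in exactly one retained orthant.

The binary expansions of $x,y,z$ split an orthant into dyadic boxes of pairwise different shapes. There are $O(\log^3N)$ shapes. Choose the shape whose boxes contain the most private points. For each retained orthant, its private points in its box of that shape, if any, form a block. These blocks contain $\Omega(k/\log^4N)$ points in total.

*Step 3: order.* The boxes of the blocks belong to one grid. No box has its index vector coordinatewise at most that of another. Otherwise it would lie in the other's orthant, contradicting privacy. In particular, no two agree in both the first and third index. Order them by decreasing first index, breaking ties by increasing third index.

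Let $f,g$ lie in the convex hulls of an earlier and a later block, and put $d=g-f$. Strict separation in a coordinate passes to convex hulls. Hence $(d(s),-d[W],d(t))$ has both a positive and a negative entry, and $d(s)<0$ or $d(t)>0$. By (2) there are three cases.

* If $d(s)<0<d(t)$, then $d$ has one zero in the window and changes from negative to positive.
* If $d(s)<0$ and $d(t)\le0$, then $d[W]<0$, so $d<0$ on $[s,t)$.
* If $d(s)\ge0$ and $d(t)>0$, then $d[W]>0$, so $d>0$ on $(s,t]$.

In each case $f\lhd_Wg$.

Remove this class and repeat. After $O(\log^5N)$ rounds, at most $h$ points remain. They form a last class with one block. ∎

**Corollary 10.** *Let $R\ge1$. An $h$-sparse family of at most $hR^2\le N$ arcs splits into $\tilde O(1)$ classes. Each class splits into nonempty* columns *$\mathcal A_1,\ldots,\mathcal A_M$, with $M=O(R^2)$ and $|\mathcal A_i|=O(h\log N)$, such that:*

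**(O)** *If $(f,W)\in\mathcal A_i$, $(g,W')\in\mathcal A_j$ and $i<j$, then either $W$ is to the left of $W'$, or $W=W'$ and $f\lhd_Wg$.*

*Moreover, each class is of one of two kinds.*

* Light: *no window occurs in two columns.*
* Heavy: *each column has a single window, and (O) also holds for $f,g$ in the convex hulls of the columns.*

*Proof.* The windows with at most $h$ arcs give the light class. Group them from left to right into columns of between $h$ and $2h$ arcs, except possibly for a smaller last column.

Apply Lemma 9 in every other window. Combine the $j$-th classes of all these windows into one class, and use the blocks as columns. ∎

## 5. Two partition steps

In the following definitions, one family is drawn from $A_0$ and the other from $B_0$, in either order.

* $F(m,n)$ is the maximum cost of $A\times B$ with $|A|\le m$ and $|B|\le n$.
* $F(m,n;h)$ is the maximum cost of $\operatorname{Rel}(\mathcal A,B)$, where $\mathcal A$ is $h$-sparse, $|\mathcal A|\le m$ and $|B|\le n$.

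Clearly $F(m,n;h)\le F(m,n)=F(n,m)$.

**Proposition 11.** *Fix $\theta>4/3$. For $R\ge1$ and $R^3\le m,n\le N$,*
$$F(m,n)\le\tilde O(R^3)\,F\!\Big(\frac nR,\frac m{R^3};\frac n{R^{1+\alpha}}\Big)+\tilde O(R^{O(1)}N^\theta),\tag{5}$$
$$F\!\Big(m,n;\frac m{R^2}\Big)\le\tilde O(R^2)\,F\!\Big(\frac nR,\frac m{R^2};\frac n{R^{1+\alpha}}\Big)+\tilde O(R^{O(1)}N^\theta).\tag{6}$$

Negating all parabolas preserves types, centres and closeness. We may therefore assume that $B$ has the larger leading coefficients. In both proofs, cut $B$ into $\tilde O(Rn)$ pieces by Lemma 8. Call a set of pairs *cheap* if its cost is $\tilde O(R^{O(1)}N^\theta)$.

Both proofs end with the same **grouping step**. Suppose there are $O(K)$ cells, each holding $\tilde O(m')$ parabolas of the first family, where $m'\ge1$. Suppose that pieces are assigned to cells, with $\tilde O(Kn/R)$ assignments in total. In each cell, divide the parabolas into groups of size at most $m'$. Divide the pieces by level, and then into groups of size at most $n/R$. This gives $\tilde O(K)$ pairs of groups. Hence the relevant pairs within cells have total cost at most
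$$\tilde O(K)\,F(n/R,\ m';\ n/R^{1+\alpha}).\tag{7}$$

### Proof of (5)

Partition $A\subset\mathbb R^3$ by a polynomial $P$ of degree at most $R$. The cells are the components of $\{P\ne0\}$. By genericity, only $O(R^3)$ points of $A$ lie on $\{P=0\}$. Their pairs are cheap, since each such point needs only two stars.

For a piece $\beta=(b,W)$, let
$$S_\beta=\{b-\lambda(x-t)^2:\lambda\in\mathbb R,\ t\in W\}\subset\mathbb R^3.$$
Assign $\beta$ to every cell met by $S_\beta$.

*Counting assignments.* Fix $b$. The polynomial $Q(\lambda,t)=P(b-\lambda(x-t)^2)$ has degree $O(R)$. So $\{Q\ne0\}$ has $O(R^2)$ components, and each maps into a single cell. A line $t=t_0$ separating two pieces meets $O(R)$ components. If $b$ has $k_b$ pieces, it therefore accounts for $O(R^2+Rk_b)$ assignments.

The total is $\tilde O(R^2n)$. Thus (7) applies with $K=R^3$ and $m'=m/R^3$.

*The remaining pairs are cheap.* Each remaining pair $(a,b)$ has its centre in a piece $\beta=(b,W)$ that is not assigned to the cell of $a$.

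Take a cylindrical algebraic decomposition adapted to $P$, in the coordinate order $(q,p,y)$. It has $R^{O(1)}$ parts, each of complexity $R^{O(1)}$. Let $\Delta$ be a part inside a cell missed by $S_\beta$. For fixed $q<q(b)$, consider
$$\{f\in\Delta:q(f)=q,\ t(f,b)\in W\}.$$
The last condition restricts $p$ to an interval. By cylindricity, this set is connected or empty. The discriminant of $b-f$ does not vanish on it, because it misses $S_\beta$.

Consequently, within $\Delta$, the type of a pair relevant to $\beta$ depends only on $q(a)$. By quantifier elimination, the values of $q$ giving either type form $R^{O(1)}$ intervals.

Build a balanced binary tree on $A\cap\Delta$, ordered by $q$. Each of these intervals selects $O(\log N)$ canonical subsets. For every canonical subset and type, collect the pieces that select it with that type. All relevant pairs in the resulting system have the same type. The systems have total size $\tilde O(R^{O(1)}N)$, so Lemma 4 shows that their union is cheap. ∎

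### Proof of (6)

Put $h=m/R^2$. It suffices to treat one class $\mathcal A_1,\ldots,\mathcal A_M$ from Corollary 10. Let $H$ bound the column sizes, with $h\le H=O(h\log N)$.

**Step 1: assign successive intervals of each $b$ to the columns.** For each $b\in B$ we choose
$$\tau_0(b)\le\tau_1(b)\le\cdots\le\tau_M(b).$$
A relevant pair $(f,b)$ from column $i$ is *local* if $t(f,b)\in[\tau_{i-1}(b),\tau_i(b)]$. We will make the nonlocal pairs cheap.

In a light class, choose the $\tau_i$ to separate the windows of successive columns. Then all relevant pairs are local.

In a heavy class, let $W_i$ be the window of column $i$. Let $T_i$ be the set of $t\in W_i$ at which $b$ is tangent to a parabola in the convex hull of that column. Such a parabola lies weakly below $b$ everywhere.

If $i<j$, $t_i\in T_i$ and $t_j\in T_j$, then $t_i\le t_j$. This is clear for different windows. For equal windows, the corresponding tangent parabolas $f,g$ satisfy
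$$(g-f)(t_j)\ge0\ge(g-f)(t_i),$$
so it follows from (O). We may therefore choose the $\tau_i$ with $T_i\subseteq[\tau_{i-1},\tau_i]$.

Let $J$ be either $W_i\cap(-\infty,\tau_{i-1})$ or $W_i\cap(\tau_i,\infty)$. All pairs $(f,b)$ from column $i$ with centre in $J$ have the same type. Otherwise, join two parabolas of opposite types by a segment in $\mathbb R^3$. Along this segment the centre varies monotonically and the discriminant vanishes somewhere. This gives a point of $T_i\cap J$, which is impossible.

For each column, sort the arcs $(b,J)$ by type and apply Lemma 4. The nonlocal pairs have cost $O(MN^\theta)$.

**Step 2: order $B$ in each column.** Define
$$S_i(b)=\{(f,W)\in\mathcal A_i:f>b\text{ somewhere on }W\}.$$
A relevant pair crosses exactly when its arc lies in $S_i(b)$.

*Claim.* For distinct $b,b'$, there are no four increasing indices at which alternately $S_i(b)\not\subseteq S_i(b')$ and $S_i(b')\not\subseteq S_i(b)$.

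Indeed, let $i<j$, and take arcs
$$(f,W)\in S_i(b)\setminus S_i(b'),\qquad (g,W')\in S_j(b')\setminus S_j(b).$$
Choose $x\in W$ and $x'\in W'$ with
$$b(x)<f(x)\le b'(x),\qquad b'(x')<g(x')\le b(x').$$
Then $x<x'$. For different windows this is clear. For equal windows it follows from (O), since $(g-f)(x')>0>(g-f)(x)$. Four alternating indices would therefore give three sign changes of the quadratic $b-b'$. This proves the claim.

Let $<_i$ order $B$ by decreasing $|S_i(b)|$, with ties broken by $<_{i-1}$ and with $<_0$ arbitrary. The claim has two consequences:

* each pair changes order at most three times;
* for each pair, $S_i(b)$ and $S_i(b')$ are incomparable under inclusion for at most three indices $i$.

Add a first element $\bot$ with $S_i(\bot)=\mathcal A_i$, and a last element $\top$ with $S_i(\top)=\varnothing$.

**Step 3: form the cells.** We imitate a random-sample trapezoidal decomposition [9, 14]. For $u,v\in B\cup\{\bot,\top\}$ and an interval $I$ of indices, consider
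$$\{b\in B:u<_ib<_iv\text{ for some }i\in I\}.$$
There are $N^{O(1)}$ such sets. By random sampling, there is $\Sigma\subseteq B$ with $|\Sigma|\le R$ such that each of these sets that misses $\Sigma$ has size $\tilde O(n/R)$.

A *trapezoid* is an ordered pair $(u,v)$ from $\Sigma\cup\{\bot,\top\}$, together with a maximal interval of indices on which $v$ immediately follows $u$ in that set. There are $O(R^2)$ changes of order within $\Sigma$, and each accounts for $O(1)$ new consecutive pairs. So there are $O(R^2)$ trapezoids.

Every arc of $\mathcal A_i$ lies in $S_i(u)\setminus S_i(v)$ for some pair $(u,v)$ consecutive at index $i$. Put the arc in one such trapezoid. We now define two kinds of cells, together with *runs* of members of $B$ through them.

*First kind.* Divide the index interval of each trapezoid into subintervals holding at most $2H$ of its arcs, with all but the last holding at least $H$. These are the cells, and there are $O(R^2)+m/H=O(R^2)$ of them.

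A run of $b$ in such a cell is a maximal subinterval on which $u<_ib<_iv$. Only $\tilde O(n/R)$ members of $B$ have a run in a given cell. Each has $O(1)$ runs there, by Step 2. Hence there are $\tilde O(Rn)$ runs in total.

*Second kind.* Each whole column $\mathcal A_i$ is also a cell. Give $b$ the run $[i,i]$ in it if $S_i(b)$ is incomparable with $S_i(\sigma)$ for some $\sigma\in\Sigma$. By Step 2 there are at most $3Rn$ such runs.

**Step 4: assign the pieces.** For every run $[i,j]$ of $b$, assign to its cell all pieces of $b$ whose windows meet $[\tau_{i-1}(b),\tau_j(b)]$.

For fixed $b$, the runs of one kind have disjoint index intervals. Their intervals $(\tau_{i-1},\tau_j]$ are therefore disjoint. Of the pieces assigned for a run, all but at most one start in this half-open interval. So the number of assignments is at most
$$\#\text{runs}+2\,\#\text{pieces}=\tilde O(Rn).$$
Thus (7) applies with $K=R^2$ and $m'=m/R^2$.

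**Step 5: the remaining pairs are cheap.** Consider a local pair $(f,b)$ whose arc lies in column $i$ and in a trapezoid bounded by $(u,v)$. Step 4 covers this pair if $u<_ib<_iv$. It also covers it if $S_i(b)$ is incomparable with $S_i(\sigma)$ for some $\sigma\in\Sigma$.

In every other case,
$$S_i(b)\supseteq S_i(u)\qquad\text{or}\qquad S_i(b)\subseteq S_i(v).$$
Under the first alternative, all relevant pairs between $b$ and $S_i(u)\setminus S_i(v)$ cross. Under the second, all are disjoint. There are $O(MR)$ choices of a column and a consecutive pair. Two applications of Lemma 4 for each choice finish the proof. ∎

## 6. Proof of Theorem 3

Fix an integer $k\ge1$. Let $D=N^\delta$, where $\delta>0$ will be small, and put
$$R_j=D^{(\alpha/2)^j}\quad(j\ge1),\qquad g=\sum_{j=1}^k(\alpha/2)^j.$$

Apply (5) with parameter $D$. Then apply (6) with parameters $R_1,\ldots,R_k$ in turn. Each output has exactly the sparsity needed for the next step, because
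$$\frac n{D^{1+\alpha}}=\frac{n/D}{R_1^2},\qquad \frac n{R_j^{1+\alpha}}=\frac{n/R_j}{R_{j+1}^2}.$$
At the end, forget sparsity. We obtain
$$F(m,n)\le\tilde O(D^{3+2g})\,F(m/u,n/v)+\tilde O(D^{O(1)}N^\theta),\qquad uv=D^{4+3g},$$
where $u,v$ are powers of $D$ that do not depend on $m,n$.

Apply this to $F(N,N)$, exchange the two arguments, and apply it again. For small $\delta$, all size conditions in Proposition 11 hold. Since $A_0,B_0$ were arbitrary,
$$c(N)\le\tilde O(D^{6+4g})\,c\big(N/D^{4+3g}\big)+\tilde O(D^CN^\theta),\tag{8}$$
where, for $\theta\le2$, the exponent $C$ depends only on $\gamma$ and $k$.

Let
$$\gamma'>\frac{6+4g}{4+3g}=\frac43+\frac2{3(4+3g)}.$$
Choose $\theta>4/3$ and $\delta>0$ with $\theta+C\delta<\gamma'$. Substituting a bound $c(x)\le Kx^{\gamma'}$ into (8), both terms on the right are smaller than $KN^{\gamma'}$ by a fixed power of $N$, up to logarithms. Induction on $N$ therefore gives $c(N)=O(N^{\gamma'})$.

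As $k\to\infty$,
$$g\to\frac{\alpha}{2-\alpha}=\frac{2-\gamma}{3\gamma-4}.$$
Writing $\gamma=4/3+1/z$, we have proved
$$c(N)=O(N^{4/3+1/z})\ \Longrightarrow\ c(N)=O(N^{4/3+1/z'})\quad\text{for all }0<z'<z+\tfrac92 .$$
The trivial bound $c(N)=O(N^2)$ is the case $z=3/2$. Finitely many repetitions reach any prescribed $z$. ∎

## 7. Proofs of the main theorems

### Theorem 1(1)

In a nonoverlapping family, each closed arc meets at most two other arcs on the same curve. Keeping a fifth of the lenses, we may assume that closed arcs on a common curve are disjoint. This survives small perturbations, so we may put the curves in generic position.

For parabolas, the result now follows from Theorem 3, (1) and Corollary 7.

For circles, we first transfer the covers. Associate to $(x_0,y_0,r)$ the parabola
$$(r-x_0)x^2+2y_0x+(r+x_0).$$
The difference of two such parabolas has discriminant $4(d^2-(r-r')^2)$, where $d$ is the distance between the circles' centres. Negating one radius gives $4(d^2-(r+r')^2)$. A small generic perturbation of the parabolas preserves these signs. By Theorem 3 and (1), on any $k$ of our circles, each of the relations
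$$d>|r-r'|\qquad\text{and}\qquad d<r+r'\tag{9}$$
is a union of bicliques with $\sum(\text{size})^{4/3}=O(k^{4/3+\varepsilon})$.

Discard the $O(n)$ lenses with an arc containing the leftmost or rightmost point of its circle. Each remaining arc lies in an open upper or lower semicircle.

For small $\eta>0$, let $\Phi(x)=\sqrt{1-x^2}$ on $|x|\le1-\eta$, and extend $\Phi$ to $\mathbb R$ along its tangent lines. Represent the semicircles of a circle $C$ by
$$U_C(x)=y_0+r\,\Phi\Big(\frac{x-x_0}r\Big),\qquad V_C(x)=y_0-r\,\Phi\Big(\frac{x-x_0}r\Big).$$
For small $\eta$, these graphs contain all the remaining lens arcs.

Since $\Phi'$ is monotone, a difference of two $U$'s, or of two $V$'s, is monotone on each side of some point. A difference $U-V$ is concave. So after tiny generic vertical shifts, the functions satisfy the assumptions of Section 3.

*An upper arc and a lower arc.* The two circles satisfy $d<r+r'$. Conversely, this inequality makes $\{U_C>V_{C'}\}$ a nonempty bounded interval. So the second cover in (9) puts all these lenses into crossing bicliques.

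*Two upper arcs.* Let the arc of $C'$ lie above that of $C$. This arc is exactly the part of $C'$ outside the disc of $C$. It follows that:

* (a) the $x$-projection of $C'$ lies strictly inside that of $C$;
* (b) the centre of $C'$ is higher than the centre of $C$;
* (c) $d>|r-r'|$.

Conversely, (a) gives $U_{C'}<U_C$ near $\pm\infty$ when $\eta$ is small. Under (a)–(c), the point of $C'$ farthest from the centre of $C$ lies on the upper half of $C'$ and above $C$. Hence $\{U_{C'}>U_C\}$ is a nonempty bounded interval.

Conditions (a) and (b) are three comparisons of real numbers. Nested binary trees cover them by bicliques of total size $O(n\log^3n)$. Apply the first cover in (9) inside each of these. Again all the lenses lie in crossing bicliques. The case of two lower arcs is symmetric.

Sum Corollary 7 over all bicliques, and absorb the logarithms into $n^\varepsilon$. ∎

### Theorem 1(2)–(4)

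For (2), we use the reduction from cutting to nonoverlapping lenses [21], in greedy form. A cut deletes a point from one curve. First cut each circle at its leftmost and rightmost points.

While two current arcs form a lens, choose one whose right vertex is leftmost, and cut both arcs at that vertex. Any later chosen lens on either of these arcs lies to the right of the cut. So the chosen lenses are nonoverlapping, and part (1) bounds their number.

For (3), every edge of the arrangement borders two faces. Each digon therefore overlaps at most two others, and at least a third of the digons form a nonoverlapping family.

For (4), choose one pair of curves at each tangency. Independently, with probability $1/2$, increase each radius by the same tiny amount, or raise each parabola by that amount. Each chosen pair turns into a tiny lens with probability at least $1/4$. Distinct tangencies on one curve occur at distinct points, so these lenses are nonoverlapping. ∎

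### Theorem 2

Cut the curves by Theorem 1(2), and join consecutive given points along each arc. The resulting graph is simple and has $O(n^2)$ crossings. Székely's crossing-lemma argument [20] gives
$$I(m,n)=O(m^{2/3}n^{2/3}+m+n^{4/3+\varepsilon}).\tag{10}$$
This suffices when $m\ge n/2$. When $n>m^3/4$, we have $I(m,n)\le2n+\binom m3=O(n)$, since three points lie on at most one curve.

In the remaining range we use a dual partition, following Aronov and Sharir [5]. Represent the curves by their coefficient vectors in $\mathbb R^3$, writing circles as $x^2+y^2+ux+vy+w=0$. The given points become planes. Put
$$r=(n/m)^{1/2},\qquad s=n/r^3=m/r\ge2.$$
Take a simplicial partition into $O(r^3)$ classes of size between $s$ and $2s$.

Two curves share at most two points, so at most two of the planes contain any one simplex. Such containments account for $O(n)$ incidences. If $m_i$ planes cross the $i$-th simplex, then $\sum m_i=O(mr^2)=O(r^3s)$. Applying (10) to each class and using concavity gives
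$$I(m,n)=O(n+r^3s^{4/3+\varepsilon})=O(n+m^{1/2}n^{5/6+\varepsilon}).\qquad∎$$

For $m\ge n$, this is the Szemerédi–Trotter bound for lines [19], up to a factor $n^\varepsilon$.
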